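\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\bbE}{\mathbb E}
\newcommand{\ent}{\operatorname{Ent}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\tc}{\,|\,}
\newcommand{\TV}{\mathrm{TV}}

\title[Quadratic dynamics on matchings]{Relative Entropy Decay and Kac's Program for the Quadratic Dynamics on Matchings}
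\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the quadratic dynamical system in which two matchings of a graph collide by switching alternating paths and cycles. Edge marginals are conserved, and the equilibria of full support are monomer-dimer measures. Rabinovich, Sinclair and Wigderson proved in 1992 that quadratic dynamics on the matchings of a tree converge in polynomial time. We determine what happens on graphs with cycles. Suppose that the graph has $n$ vertices and that the initial marginals lie in $1-\delta$ times the matching polytope. For the standard switching rules, convergence in relative entropy takes $O(n\log^2 n)$ generations, with a prefactor that is polynomial in $1/\delta$ on bipartite graphs and at most $\delta^{-O(1/\delta)}$ on all graphs. In general the prefactor is not polynomial: on certain planar graphs of maximum degree three, convergence takes exponential time although $\delta=n^{-6}$. The upper bounds also hold for a finite population of polynomial size. The proof resembles in outline the approach of Caputo and Morellini to nonlinear spin exchange, and relies on a quantitative blossom lemma.
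\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

The subject of this paper is the quadratic recursion
\begin{equation}\label{eq:dyn}
p_{t+1}=p_t\circ p_t,\qquad t=0,1,2,\dots,
\end{equation}
where $p_t$ is a probability distribution on the matchings of a finite graph. The union of two matchings splits into common edges, alternating paths and alternating cycles. Along any of these paths or cycles, the two matchings can trade their edges and remain matchings. The \emph{collision product} $p\circ p$ is the law of an offspring when two independent samples from $p$ trade edges in this way. Thus \eqref{eq:dyn} is a combinatorial Boltzmann equation with one conservation law for each edge.

A dynamics of this kind is the main example in the paper of Rabinovich, Sinclair and Wigderson \cite{RSW}, which began the computational study of quadratic systems. They proved that convergence takes polynomial time when the graph is a tree. To our knowledge, the rate of convergence on graphs with cycles has remained open since.

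Cycles create a real obstruction. Already on $K_{2,3}$ there are stationary states that do not maximize entropy given their marginals. These marginals lie on the boundary of the matching polytope, so any general bound has to involve the distance from that boundary. The question is then whether the convergence time is polynomial in the size of the graph and in the inverse of this distance. We show that it is for all bipartite graphs, and that it is not for general graphs. At a fixed distance from the boundary, we prove convergence in nearly linear time on every graph, with no condition on the degrees or on the support of the initial state.

\subsection{Matchings and monomer-dimer measures}
Let $G=(V,E)$ be a simple graph with $n\ge2$ vertices and $m$ edges. Let $\Omega$ be the set of its matchings, and $\cP(\Omega)$ the set of probability measures on $\Omega$. A vertex is \emph{exposed} in $M\in\Omega$ if it belongs to no edge of $M$. The marginals of $p\in\cP(\Omega)$ are $x_e(p)=p(e\in M)$, and the \emph{matching polytope} is $\cM=\{x(p):p\in\cP(\Omega)\}$.

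\begin{definition}
Let $0<\delta\le1/2$. A vector $x$ has \emph{slack} $\delta$ if $x\in(1-\delta)\cM$. A measure $p$ has slack $\delta$ if $x(p)$ does.
\end{definition}

On a bipartite graph this just says that every vertex is exposed with probability at least $\delta$. On any graph it holds if the empty matching has probability at least $\delta$. Edges with $x_e=0$ never appear in the evolution. We delete them, so that $x_{\min}=\min_ex_e>0$.

The monomer-dimer measure with activities $\lambda\in(0,\infty)^E$ is
\[
\mu_\lambda(M)\propto\lambda(M):=\prod_{e\in M}\lambda_e,\qquad M\in\Omega.
\]
A positive vector $x$ with positive slack is an interior point of $\cM$. By the theory of exponential families \cite[Section 3]{WJ}, exactly one monomer-dimer measure has marginals $x$. We call it $\pi_x$.

\subsection{Collision kernels}
Let $z=(M,M')\in\Omega^2$ and let $\Gamma$ be a connected component of the symmetric difference $M\triangle M'$. To \emph{switch} $\Gamma$ is to replace $z$ by $(M\triangle\Gamma,M'\triangle\Gamma)$. If a vertex $u$ is exposed in exactly one of $M,M'$, then it is an end of a path of $M\triangle M'$, and $T_uz$ denotes the result of switching this path. Otherwise $T_uz=z$. Each $T_u$ is an involution of $\Omega^2$. We write $\|\cdot\|$ for the $\ell^2$ norm with respect to counting measure.

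\begin{definition}\label{def:kernel}
A Markov kernel $Q$ on $\Omega^2$ is a \emph{collision kernel with rate $\kappa\in(0,1]$} if:
\begin{enumerate}
\item $Q$ is a symmetric matrix, and it commutes with the map $(M,M')\mapsto(M',M)$;
\item $Q(z,z')>0$ only if $z'$ arises from $z$ by switching a set of components;
\item for all $\phi:\Omega^2\to\mathbb R$,
\begin{equation}\label{eq:rate}
\|\phi\|^2-\|Q\phi\|^2\ge\kappa\sum_{u\in V}\|\phi-\phi\circ T_u\|^2.
\end{equation}
\end{enumerate}
The collision product $p\circ p$ is the first marginal of $(p\otimes p)Q$.
\end{definition}

The first two conditions make \eqref{eq:dyn} a symmetric quadratic system. We use the third so that nothing depends on the particular rule for choosing components. The following rates are verified in Section~\ref{sec:prelim}.

\begin{example}[Single switch]\label{ex:single}
Pick a component uniformly at random and switch it with probability $1/2$. One can take $\kappa=1/(4n)$.
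\end{example}

\begin{example}[Uniform crossover]\label{ex:uniform}
Switch each component independently with probability $1/2$. Again one can take $\kappa=1/(4n)$.
\end{example}

\begin{example}[General aperiodic rules]\label{ex:general}
Suppose that $Q$ satisfies (1) and (2), and that $Q(z,z)\ge a$ and $Q(z,T_uz)\ge b$ for all $z,u$. One can take $\kappa=ab/2$.
\end{example}

\subsection{Entropy decay}
Write $H(p\tc\mu)=\sum p\log(p/\mu)$ for the relative entropy, and set
\begin{equation}\label{eq:theta}
\theta=\begin{cases}
\delta^2/8&\text{if $G$ is bipartite},\\
(\delta^2/8)\,(\delta/4)^{12/\delta}&\text{otherwise},
\end{cases}
\qquad L(\eta)=1+\log\frac1\eta .
\end{equation}
Throughout, $C$ denotes an absolute constant whose value may change. Our main result is the following.

\begin{theorem}\label{th:main}
Let $G$ be any graph and $Q$ a collision kernel with rate $\kappa$. Let $p_0$ have slack $\delta$ and marginals $x$. Then the solution of \eqref{eq:dyn} satisfies
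\begin{equation}\label{eq:main}
H(p_t\tc\pi_x)\le(1-\alpha)^t\,H(p_0\tc\pi_x),\qquad\alpha=\frac{\kappa\,\theta^{10}}{2L(x_{\min})}.
\end{equation}
Moreover, whatever the value of $x_{\min}$, for every $\varepsilon\in(0,1)$ one has $H(p_t\tc\pi_x)\le\varepsilon$ as soon as
\begin{equation}\label{eq:T}
t\ge T(\varepsilon):=\frac{C}{\kappa\,\theta^{10}}\,\log^2\frac n{\theta\varepsilon}.
\end{equation}
\end{theorem}

Pinsker's inequality turns these into bounds in total variation. For Examples~\ref{ex:single} and~\ref{ex:uniform} and fixed $\delta$, the convergence time is $O(n\log^2(n/\varepsilon))$. It is polynomial in $n$ and $1/\delta$ on bipartite graphs. On general graphs it is polynomial in $n$ when $\delta\ge\log\log n/\log n$. We have not tried to optimize the power of $\theta$.

\begin{remark}
For Example~\ref{ex:single}, the dependence on $n$ is optimal up to logarithms. Let $G$ consist of $n/2$ disjoint edges and let $p_0$ be uniform on $\{\emptyset,E\}$. Then $\pi_x$ is uniform on $\Omega$, while under $p_t$ the size of the matching is within $t$ of $0$ or of $n/2$.
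\end{remark}

The dependence on the slack cannot be removed, and the distinction in \eqref{eq:theta} is necessary.

\begin{theorem}\label{th:slow}
\leavevmode
\begin{enumerate}
\item On $K_{2,3}$, for every $\delta$ there is $p_0$ with slack $\delta$ such that, for every collision kernel, $\|p_t-\pi_x\|_{\TV}\ge\frac12(1-\delta-16\delta t)$.
\item For every sufficiently large odd $n$, there is a planar graph with $n$ vertices and maximum degree three with the following property. For every collision kernel with rate $\kappa$, there is $p_0$ with full support and slack $n^{-6}$ such that
\[
\|p_t-\pi_x\|_{\TV}\ge\kappa\,n^{-7}\qquad\text{for all }t\le\kappa\,2^{n/3}.
\]
\end{enumerate}
\end{theorem}

In particular, on general graphs the time to reach distance $\varepsilon$ is not bounded by any polynomial in $n$, $1/\kappa$, $1/\delta$ and $1/\varepsilon$.

\subsection{Kac's program}
The recursion \eqref{eq:dyn} describes an infinite population, and a direct simulation of $p_t$ uses $2^t$ samples from $p_0$. For general quadratic systems, sampling from $p_t$ is PSPACE-hard \cite{ARV}. It is therefore important to know whether a finite population behaves in the same way.

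Following Kac \cite{Kac}, take an even number $N$ of \emph{particles} $M_1,\dots,M_N\in\Omega$. In each generation the particles are paired uniformly at random, and the pairs collide independently according to $Q$. The vector $x=\frac1N\sum_i\mathbf 1_{M_i}$ is conserved. Let $F_t$ be the law of the population at time $t$, listed in uniformly random order.

\begin{theorem}\label{th:kac}
Let $Q$ be a collision kernel with rate $\kappa$, and let $\varepsilon\in(0,1)$. Start from any population for which $x$ has slack $\delta$. If $N\ge(n/(\kappa\theta\varepsilon))^C$ and $t\ge T(\varepsilon)$, then
\[
H(F_t\tc\pi_x^{\otimes N})\le\varepsilon N .
\]
Moreover, the joint law of any $j$ particles has relative entropy at most $j\varepsilon$ with respect to $\pi_x^{\otimes j}$.
\end{theorem}

Thus, whenever $1/\kappa$ and $1/\theta$ are polynomial, a population of polynomial size samples the monomer-dimer measure with prescribed marginals in polynomial time, without computing its activities.

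\subsection{Related work}
The tree theorem of \cite{RSW} is the closest earlier result. We quote it in qualitative form only, and we make no use of it. Rates of convergence were later obtained for recombination models \cite{RRS,CS18,CP} and for the high-temperature Ising model \cite{CS24,CM}.

Recently, Abbaszadeh Minab, Caputo, Chen, Morellini and Sinclair \cite{ACCMS} studied exchange dynamics for independent sets. For the dynamics that conserves all marginals, they prove rapid convergence when the marginals are at most $(1-\delta)/(3(\Delta+1))$, where $\Delta$ is the maximum degree. On a line graph, this dynamics switches the components that consist of a single edge. For matchings of a regular graph of large degree, their condition requires every vertex to be covered with probability at most about $1/6$. Theorem~\ref{th:main} uses longer paths and reaches the whole interior of the polytope.

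Our strategy resembles that of Caputo and Morellini \cite{CM}, whose work motivates our study of Kac's program. They reduce entropy decay to a nonlinear log-Sobolev inequality at fixed values of the conserved quantities. They obtain it from an inequality for a linear chain that is \emph{uniform in the external fields} and is proved by localization. We make the same reduction, but our route to the inequality differs in two ways. In \cite{CM} the linear chain is the whole particle system. Here it is one particle exchanging edges with a frozen population, as in McKean's view of nonlinear equations \cite{McK}, and the external fields are determined by that population. As a result, we reach the nonlinear inequality first and then transfer it to the particles, by the conditioning argument used in information-theoretic de Finetti theorems \cite{RT,BH}.

For the linear inequality we use localization by coordinates \cite{CE}, together with the canonical paths of Jerrum and Sinclair \cite{JS}. This combination is due to Chen, Feng, Ju, Miao, Yin and Zhang \cite{CFJMYZ}, and we adapt their proof to non-uniform activities. See \cite{MY} for recent mixing bounds for the linear chain.

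The main new step is to bound the fields generated by a population that is far from equilibrium. At equilibrium, Kahn and Kayll \cite{KK} proved that the activities of $\pi_x$ satisfy $\lambda_e\le K(\delta)x_e$. Proposition~\ref{prop:irr} extends this to arbitrary measures, with an error controlled by the entropy production. Its proof draws on the alternating path arguments behind K\H onig's edge colouring theorem and Gallai's lemma \cite{LP}, and on the use of elementary sets in multigraph edge colouring \cite{SSTF}.

\subsection{Plan of the paper}
Section~\ref{sec:struct} contains the H-theorem and the blossom lemma. In Section~\ref{sec:lsi} we establish the linear and nonlinear log-Sobolev inequalities and prove Theorem~\ref{th:main}. The particle system is treated in Section~\ref{sec:kac}. Section~\ref{sec:slow} proves Theorem~\ref{th:slow} and ends with some open questions.

\section{Structural properties of the quadratic dynamics}\label{sec:struct}

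\subsection{Preliminary facts}\label{sec:prelim}
By Definition~\ref{def:kernel}(1), both marginals of $(p\otimes p)Q$ equal $p\circ p$. Switching preserves $\mathbf 1_M+\mathbf 1_{M'}$, and so $x(p\circ p)=x(p)$.

Let $S$ denote Shannon entropy. Since $\log\mu_\lambda(M)$ is an affine function of $\mathbf 1_M$, every $p$ with marginals $x$ satisfies
\begin{equation}\label{eq:pyth}
H(p\tc\pi_x)=S(\pi_x)-S(p),\qquad H(p\tc\mu_\lambda)=H(p\tc\pi_x)+H(\pi_x\tc\mu_\lambda)
\end{equation}
for all $\lambda$. In particular $H(p\tc\pi_x)\le\log|\Omega|\le n^2$.

We now check the rates in the examples. The pairs obtained from a given $z$ by switching form a cube $\{0,1\}^r$, with $r\le n/2$. On this cube each $T_u$ is the identity or flips one coordinate, and each coordinate is flipped by at most two of the $T_u$. In the orthonormal Walsh basis, the sum in \eqref{eq:rate} is therefore at most $8\sum_A|A|\hat\phi(A)^2$. The eigenvalue $q_A$ of $Q$ is $1-|A|/r$ in Example~\ref{ex:single}, and $\mathbf 1(A=\emptyset)$ in Example~\ref{ex:uniform}. In both cases $1-q_A^2\ge2|A|/n$, which gives $\kappa=1/(4n)$. In Example~\ref{ex:general}, the left side of \eqref{eq:rate} equals $\frac12\sum_{z,z'}Q^2(z,z')(\phi(z)-\phi(z'))^2$. Moreover $Q^2(z,T_uz)\ge2ab$ when $T_uz\ne z$. Since a path has two ends, this gives $\kappa=ab/2$.

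\subsection{Entropy production}
For $p\in\cP(\Omega)$, $P=p\otimes p$ and $A\subset\Omega^2$, define
\[
\cD_u(A)=\sum_{z\in A}\Big(\sqrt{P(z)}-\sqrt{P(T_uz)}\Big)^2,\qquad\cD_u=\cD_u(\Omega^2),\qquad\cD(p)=\sum_{u\in V}\cD_u .
\]
The inequality $a\le2b+2(\sqrt a-\sqrt b)^2$ gives the \emph{switching bound}
\begin{equation}\label{eq:switch}
P(A)\le2P(T_uA)+2\cD_u(A).
\end{equation}
For any probability $R$ on $\Omega^2$, set $\cG(R)=\|\sqrt R\|^2-\|Q\sqrt R\|^2$. The first part of the next lemma is a standard estimate for discrete-time chains; see \cite{Mic}.

\begin{lemma}[H-theorem]\label{lem:H}
For every probability $R$ on $\Omega^2$, one has $S(RQ)-S(R)\ge\cG(R)$. If $p$ has marginals $x$, then
\begin{equation}\label{eq:H}
H(p\tc\pi_x)-H(p\circ p\tc\pi_x)\ge\tfrac\kappa2\,\cD(p).
\end{equation}
\end{lemma}

\begin{proof}
Write $\ent_\nu f=\nu[f\log f]-\nu[f]\log\nu[f]$. If $\phi\ge0$ and $\nu[\phi^2]=1$, Jensen's inequality gives $\ent_\nu\phi^2\ge-2\log\nu[\phi]\ge1-\nu[\phi]^2$. By homogeneity, $\ent_\nu\phi^2\ge\var_\nu\phi$ for all $\phi\ge0$. As $Q$ is symmetric,
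\[
S(RQ)-S(R)=\sum_z\ent_{Q(z,\cdot)}R\ge\sum_z\var_{Q(z,\cdot)}\sqrt R=\cG(R).
\]
For $P=p\otimes p$, subadditivity gives $2S(p\circ p)\ge S(PQ)$, and \eqref{eq:rate} gives $\cG(P)\ge\kappa\cD(p)$. Now use \eqref{eq:pyth}.
\end{proof}

\subsection{Irreducibility}
For the rest of this section, fix $p$ with slack $\delta$ and marginals $x$. Let $X_u$ be the event that $u$ is exposed, and write
\[
y_u=p(X_u),\qquad y_{uv}=p(X_u\cap X_v).
\]
Note that $y_u\ge\delta$. A particle can give away the single edge $uv$ only to a partner that exposes both $u$ and $v$, so we need lower bounds on $y_{uv}$. The marginals alone do not provide them. However, a small value of $y_{uv}$ forces entropy production.

\begin{proposition}[Irreducibility]\label{prop:irr}
Let $\cB$ be the set of vertices $u$ that have a neighbour $v$ with $y_{uv}<\theta$. Then
\[
|\cB|\le\frac5{\delta\theta}\,\cD(p).
\]
\end{proposition}

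The proof rests on two lemmas. Both use the following property of $T_u$. It exchanges the status of $u$, exposed or covered, between the two matchings. The only other vertex whose status can change is the other end of the switched path.

\begin{lemma}\label{lem:konig}
\leavevmode
\begin{enumerate}
\item For distinct vertices $u,v,w$, one has $\delta\,y_{uw}\le2(y_{uv}+y_{vw}+\cD_v)$.
\item For every $w$, at most $2/\delta$ vertices $u\ne w$ satisfy both $y_{uw}\le\delta^2/8$ and $\cD_u\le\delta^2/8$. If $G$ is bipartite, none of them is adjacent to $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A=(X_u\cap X_w)\times X_v$. After applying $T_v$, the first matching exposes $v$ and at least one of $u,w$. Hence (1) follows from \eqref{eq:switch}.

For (2), let $\Lambda_u\subset X_u\times X_w$ be the set of pairs in which $u$ and $w$ are the two ends of a path of $M\triangle M'$. On $(X_u\times X_w)\setminus\Lambda_u$, the second matching exposes both $u$ and $w$ after applying $T_u$. For $u$ as in the statement, \eqref{eq:switch} gives
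\[
P(\Lambda_u)\ge y_uy_w-2y_{uw}-2\cD_u\ge y_uy_w-\delta^2/2\ge\delta y_w/2 .
\]
The sets $\Lambda_u$ are disjoint subsets of $\Omega\times X_w$, so there are at most $2/\delta$ such vertices $u$. On $\Lambda_u$, the path starts at $u$ with an edge of $M'$ and ends at $w$ with an edge of $M$. It therefore has even length. In a bipartite graph, $u$ and $w$ then lie on the same side.
\end{proof}

Part (2) is enough for bipartite graphs. In general, the obstruction is a set $U$ in which two vertices are almost never exposed together. The next lemma shows that such a set can always be enlarged. Otherwise it would behave like a blossom and violate the slack. Set $x_{uw}=0$ if $uw\notin E$, and define
\[
\bar\cD_u=\cD_u+\sum_wx_{uw}\cD_w,\qquad\text{so that}\qquad\sum_u\bar\cD_u\le2\cD(p).
\]

\begin{lemma}[Blossom lemma]\label{lem:blossom}
Let $U\subset V$ with $|U|\ge2$, and let $a>0$. Suppose that $y_{uv}\le a$ and $\bar\cD_u\le a$ for all distinct $u,v\in U$, and that $b:=2^7|U|^2\delta^{-3}a\le1$. Then $y_{uw}<b$ for some $u\in U$ and $w\notin U$.
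\end{lemma}

\begin{proof}
Suppose that $y_{uw}\ge b$ whenever $u\in U$ and $w\notin U$. For $u\in U$, let $O_u$ be the event that $u$ is matched to a vertex outside $U$. Fix distinct $u,v\in U$. We show that
\begin{equation}\label{eq:two}
p\big((X_u\cup O_u)\cap(X_v\cup O_v)\big)\le\frac{105\,a}{\delta^2b}.
\end{equation}

\emph{Step 1: removing an outgoing edge.} Let $B$ be either $X_u$ or $O_u$. For a neighbour $w\notin U$ of $v$, let
\[
A_w=\{M\in B:vw\in M\}\times(X_v\cap X_w).
\]
These sets are disjoint. On $A_w$, the map $T_v$ moves the single edge $vw$ from the first matching to the second, and the first matching stays in $B$. By \eqref{eq:switch},
\[
p(M\in B,\ vw\in M)\,y_{vw}\le2x_{vw}\,p(B\cap X_v\cap X_w)+2\cD_v(A_w).
\]
Dividing by $y_{vw}\ge b$ and summing over $w$, we obtain
\begin{equation}\label{eq:remove}
p(B\cap O_v)\le2\sum_{w\notin U}x_{vw}\,\frac{p(B\cap X_v\cap X_w)}{y_{vw}}+\frac{2a}b .
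\end{equation}
For $B=X_u$, each numerator is at most $a$, and $\sum_wx_{vw}\le1$. Since the roles of $u$ and $v$ can be exchanged,
\begin{equation}\label{eq:one}
p(X_u\cap O_v)\le4a/b,\qquad p(O_u\cap X_v)\le4a/b .
\end{equation}

\emph{Step 2: two outgoing edges.} Fix $w\notin U$ and put $r_w=p(O_u\cap X_v\cap X_w)$. The set $A=(O_u\cap X_v\cap X_w)\times X_u$ has $P(A)\ge\delta r_w$. On $A$, the vertex $u$ is an end of a path $\Gamma$ of $M\triangle M'$.

If the other end of $\Gamma$ is not $v$, then after applying $T_u$ the first matching exposes $u$ and $v$. By \eqref{eq:switch}, this part of $A$ has probability at most $4a$.

If the other end is $v$, then $w$ does not lie on $\Gamma$, because it is exposed in $M$ and is not an end of $\Gamma$. So $T_w$ leaves $\Gamma$ untouched, and it maps this part of $A$ into $(O_u\cap X_v)\times(X_u\cap X_w)$. Using \eqref{eq:switch} and \eqref{eq:one}, and adding the two parts,
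\[
\delta r_w\le4a+\frac{8a}b\,y_{uw}+2\cD_w .
\]
Lemma~\ref{lem:konig}(1) and $a\le b\le y_{vw}$ give $y_{uw}\le6y_{vw}/\delta$. Since $\sum_wx_{vw}\cD_w\le a$, it follows that
\[
\sum_{w\notin U}x_{vw}\frac{r_w}{y_{vw}}\le\frac a{\delta b}\Big(6+\frac{48}\delta\Big)\le\frac{51\,a}{\delta^2b}.
\]
Now \eqref{eq:remove} with $B=O_u$ yields $p(O_u\cap O_v)\le102a/(\delta^2b)+2a/b$. Together with \eqref{eq:one}, the bound $y_{uv}\le a/b$ and $\delta\le1/2$, this proves \eqref{eq:two}.

\emph{Step 3: conclusion.} Sum \eqref{eq:two} over the $\binom{|U|}2$ pairs. By the choice of $b$, with probability greater than $1-\delta$ at most one vertex of $U$ fails to be matched inside $U$. In that case $M$ has $\lfloor|U|/2\rfloor$ edges inside $U$. Hence $\sum_{e\subset U}x_e>(1-\delta)\lfloor|U|/2\rfloor$, which contradicts $x\in(1-\delta)\cM$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:irr}}
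If $G$ is bipartite, Lemma~\ref{lem:konig}(2) shows that $\cD_u>\theta$ for every $u\in\cB$, and the claim follows.

In the general case, call $u$ \emph{quiet} if $\bar\cD_u\le\theta$. Say that $u$ is \emph{attached} to $w\ne u$ if $u$ is quiet and $y_{uw}\le\delta^2/8$. At most $2\cD(p)/\theta$ vertices are not quiet. By Lemma~\ref{lem:konig}(2), at most $2/\delta$ vertices are attached to any given vertex. Since $2(1+2/\delta)\le5/\delta$, it suffices to show that every quiet $u\in\cB$ is attached to a vertex that is not quiet.

Suppose that $u$ is a counterexample. Put $J=\lfloor2/\delta\rfloor$ and $a_j=(4/\delta)^{6j}\theta$. By \eqref{eq:theta}, $a_j\le\delta^2/8$ for $0\le j\le J$. For these $j$ we construct sets $U_j\ni u$ of size $j+2$ such that $y_{vv'}\le a_j$ for all distinct $v,v'\in U_j$. Since $u\in\cB$, a set $U_0$ exists.

Given $U_j$, the vertex $u$ is attached to all its other elements. They are therefore quiet, and hence attached to $u$. This shows that
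\begin{equation}\label{eq:size}
j+1\le2/\delta ,
\end{equation}
and in particular $|U_j|^2\le8/\delta^2$. If $j<J$, apply Lemma~\ref{lem:blossom} with $a=a_j$. This is allowed because $b\le2^{10}\delta^{-5}a_j\le a_{j+1}\le1$. We find $v\in U_j$ and $w\notin U_j$ with $y_{vw}<b$. For every other $v'\in U_j$, Lemma~\ref{lem:konig}(1) gives
\[
y_{v'w}\le\frac2\delta\,(2a_j+b)\le\frac{4b}\delta\le a_{j+1}.
\]
So we can take $U_{j+1}=U_j\cup\{w\}$. At $j=J$, inequality \eqref{eq:size} is false. This contradiction ends the proof. \qed

\section{Relative entropy decay for the nonlinear equation}\label{sec:lsi}

\subsection{Nonlinear log-Sobolev inequality}
Theorem~\ref{th:main} is a consequence of the following estimate, which does not involve the kernel.

\begin{theorem}\label{th:nlsi}
Let $p$ have slack $\delta$ and marginals $x$. For every $\eta\in(0,1]$,
\[
H(p\tc\pi_x)\le\theta^{-10}\Big(L(\eta)\,\cD(p)+\sum_{e:\,x_e<\eta}\sqrt{x_e}\Big).
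\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:main} assuming Theorem \ref{th:nlsi}]
All $p_t$ have marginals $x$. Put $H_t=H(p_t\tc\pi_x)$. By \eqref{eq:H}, $\cD(p_t)\le2(H_t-H_{t+1})/\kappa$. The choice $\eta=x_{\min}$ gives \eqref{eq:main}. The choice
\begin{equation}\label{eq:eta}
\eta=\big(\varepsilon\theta^{10}/(4n^2)\big)^2
\end{equation}
gives $H_t\le(H_t-H_{t+1})/\alpha'+\varepsilon/4$, where $\alpha'=\kappa\theta^{10}/(2L(\eta))$. Hence $H_t\le\varepsilon/4+(1-\alpha')^tn^2$, which implies \eqref{eq:T}.
\end{proof}

\subsection{One particle in a frozen population}
The Markov chain that deletes each edge at rate one, and inserts $e$ at rate $\lambda_e$ when possible, is reversible for $\mu_\lambda$. Its Dirichlet form is
\[
\cE(g)=\sum_{e\in E}\cE_e(g),\qquad\cE_e(g)=\sum_{M\ni e}\mu_\lambda(M)\big(g(M)-g(M-e)\big)^2 .
\]
We need an inequality that is uniform over all activities satisfying
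\begin{equation}\label{eq:K}
\sum_{e\ni v}\lambda_e\le K\qquad\text{for all }v\in V.
\end{equation}

\begin{theorem}\label{th:linear}
Assume \eqref{eq:K}. For every $p\in\cP(\Omega)$ and $\eta\in(0,1]$, with $g=\sqrt{p/\mu_\lambda}$,
\begin{multline*}
H(p\tc\mu_\lambda)\le48(1+K)^6\Big(2+\log\frac{(1+K)^2}\eta\Big)\,\cE(g)\\
+\sum_{e:\,\lambda_e<\eta}\Big(x_e(p)\log\frac{(1+K)^2}{\lambda_e}+\lambda_e\Big).
\end{multline*}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:nlsi} assuming Theorem \ref{th:linear}]
For $e=uv$, write $y_e=y_{uv}$ and $X_e=X_u\cap X_v$. A population with law $p$ offers the edge $e$ with probability $x_e$ and can accept it with probability $y_e$. This suggests the activities
\[
\lambda_e=\frac{x_e}{\max\{y_e,\theta\}}.
\]
Put $K=1/\theta\ge32$. Then $x_e\le\lambda_e\le Kx_e$, so \eqref{eq:K} holds. For $g=\sqrt{p/\mu_\lambda}$,
\[
\cE_e(g)=\sum_{M\in X_e}\Big(\sqrt{p(M+e)}-\sqrt{\lambda_e\,p(M)}\Big)^2 .
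\]

Suppose first that $y_e\ge\theta$. Define
\[
\rho_e=(x_ey_e)^{-1/2}\sum_{M\in X_e}\sqrt{p(M+e)p(M)}\in[0,1].
\]
Then $\cE_e(g)=2x_e(1-\rho_e)$. On $A_e=\{M:e\in M\}\times X_e$, the map $T_u$ moves the single edge $e$, for either end $u$ of $e$. Therefore
\begin{align*}
\cD_u(A_e)&=\sum_{M,M'\in X_e}\Big(\sqrt{p(M+e)p(M')}-\sqrt{p(M)p(M'+e)}\Big)^2\\
&=2x_ey_e(1-\rho_e^2)\ge\theta\,\cE_e(g).
\end{align*}
For fixed $u$, the sets $A_e$ with $e\ni u$ are disjoint. So these edges contribute at most $\cD(p)/(2\theta)$ to $\cE(g)$.

If $y_e<\theta$, then $\cE_e(g)\le x_e+\lambda_ey_e\le2x_e$, and both ends of $e$ lie in $\cB$. These edges contribute at most $|\cB|$. By Proposition~\ref{prop:irr},
\[
\cE(g)\le\Big(\frac12+\frac5\delta\Big)\frac{\cD(p)}\theta\le K^2\,\cD(p).
\]

By \eqref{eq:pyth}, $H(p\tc\pi_x)\le H(p\tc\mu_\lambda)$, and we apply Theorem~\ref{th:linear}. Since $K\ge32$, the coefficient of $\cE(g)$ there is at most $58K^6\cdot\frac K2L(\eta)\le K^8L(\eta)$. If $\lambda_e<\eta$, then $x_e<\eta$, and the corresponding error term is at most $3Kx_e+x_e\log(1/x_e)\le4K\sqrt{x_e}$. The theorem follows.
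\end{proof}

\begin{remark}
Paths of even length cannot be left out of \eqref{eq:rate}. On the hexagon, the uniform measure on the three pairs of opposite edges has slack $1/3$. It is stationary for every rule that switches only paths of odd length. On the other hand, suppose that $y_u+y_v\ge1+\delta$ for every edge $uv$. Then $y_{uv}\ge\delta$, and the proof above works on any graph with $\theta=\delta^2/8$, using only switches of single edges.
\end{remark}

\subsection{Proof of Theorem \ref{th:linear}}
We follow the method of \cite{CFJMYZ}. Write $\mu=\mu_\lambda$, and let $\omega(U)$ be the $\mu$-probability that all vertices of $U$ are exposed. For $v\notin U$,
\[
\omega(U)=\omega(U\cup\{v\})+\sum_{v'\notin U}\lambda_{vv'}\,\omega(U\cup\{v,v'\}),
\]
where $v'$ runs over neighbours of $v$. The sum is at most $K\omega(U\cup\{v\})$. Hence $\omega(U\cup\{v\})\ge\omega(U)/(1+K)$. Moreover, with $\varrho=K/(1+K)$,
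\begin{equation}\label{eq:step}
\sum_{v'\notin U}\lambda_{vv'}\,\omega(U\cup\{v,v'\})\le
\begin{cases}\varrho\,\omega(U)&\text{if }v\notin U,\\(1+K)\,\varrho\,\omega(U)&\text{if }v\in U.\end{cases}
\end{equation}
We start with a local estimate. For $g\ge0$, define
\[
\cV_e(\mu,g)=\mu(e\in M)\,\mu(e\notin M)\Big(\mu[g^2\tc e\in M]^{1/2}-\mu[g^2\tc e\notin M]^{1/2}\Big)^2 .
\]

\begin{lemma}\label{lem:local}
Under \eqref{eq:K}, one has $\sum_e\cV_e(\mu,g)\le48(1+K)^6\,\cE(g)$.
\end{lemma}

\begin{proof}
Let $(M,M')$ have law $\mu\otimes\mu$. Switching the component $\Gamma$ that contains $e$ is a measure-preserving bijection from $\{e\in M\setminus M'\}$ to $\{e\in M'\setminus M\}$. Conditionally on the first event, $M$ has law $\mu(\cdot\tc e\in M)$ and $M\triangle\Gamma$ has law $\mu(\cdot\tc e\notin M)$. By the triangle inequality in $L^2$, and summing over $e$,
\[
\sum_e\cV_e(\mu,g)\le\bbE\sum_\Gamma|\Gamma|\,\big(g(M)-g(M\triangle\Gamma)\big)^2 .
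\]
Here $\Gamma$ runs over the components of $M\triangle M'$, and $|\Gamma|$ is the number of edges.

Number the edges of $\Gamma$ consecutively, starting with an edge of $M$ if $\Gamma$ is a cycle. Let $I$ run, in increasing order, through the empty set, the initial segments that end with an edge of $M$, and $\Gamma$ itself. Each $M\triangle I$ is a matching. It exposes at most two \emph{inner} vertices of $\Gamma$, that is, vertices of degree two in $\Gamma$. We pass from one of these matchings to the next by deleting at most one edge and then inserting at most one. This joins $M$ to $M\triangle\Gamma$ by $|\Gamma|$ distinct moves. Each move is between some $Z$ and $Z-h$, where $h\in Z\cap\Gamma$ and $Z$ is one of the $M\triangle I$. By the Cauchy--Schwarz inequality,
\[
\sum_e\cV_e(\mu,g)\le\sum_Z\sum_{h\in Z}W(Z,h)\,\big(g(Z)-g(Z-h)\big)^2 ,
\]
where $W(Z,h)$ is the sum of $\mu(M)\mu(M')|\Gamma|^2$ over the triples $(M,M',\Gamma)$ that use this move.

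Fix $Z$, $h$ and $\Gamma$. Then $M\setminus\Gamma=Z\setminus\Gamma$, and there are two ways to divide $\Gamma$ between $M$ and $M'$. The set $M'\setminus\Gamma$ is a matching that avoids the vertex set $V(\Gamma)$. Since $\lambda(M)\lambda(M')=\lambda(Z)\lambda(\Gamma\setminus Z)\lambda(M'\setminus\Gamma)$,
\begin{equation}\label{eq:W}
W(Z,h)\le2\mu(Z)\sum_\Gamma|\Gamma|^2\,\lambda(\Gamma\setminus Z)\,\omega(V(\Gamma)).
\end{equation}
The sum is over paths and cycles $\Gamma\ni h$ that contain every edge of $Z$ meeting $V(\Gamma)$, and that have at most two inner vertices exposed in $Z$.

Order the two ends of $h$. Walk along $\Gamma$ away from $h$, starting at the first end. If $\Gamma$ is a path, do the same afterwards from the second end. Let $f_1,\dots,f_j$ be the edges of $\Gamma\setminus Z$, with the order and orientation in which they are met. Let $j_1$ be the number met on the first walk. These edges determine $\Gamma$, and $|\Gamma|\le2j+1$.

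Given $j_1$ and $f_1,\dots,f_{i-1}$, the tail of $f_i$ is determined. At the start of a walk it is an end of $h$. Otherwise it is the $Z$-partner of the head of $f_{i-1}$, or that head itself if it is exposed in $Z$. The last case occurs at most twice, and it is the only case in which the tail belongs to an earlier $f_{i'}$. The head of $f_i$ never belongs to an earlier $f_{i'}$.

Bound $\omega(V(\Gamma))$ by $\omega(f_1\cup\dots\cup f_j)$, and insert a factor $(1+K)^{-1}$ for each occurrence of the last case. Summing successively over $f_j,\dots,f_1$ by \eqref{eq:step} gives at most $\varrho^j$. So for given $j$ and $j_1$, the sum of $\lambda(\Gamma\setminus Z)\omega(V(\Gamma))$ is at most $(1+K)^2\varrho^j$. Finally, $(2j+1)^2\le4(j+2)(j+3)$, and \eqref{eq:W} yields
\[
\frac{W(Z,h)}{\mu(Z)}\le8(1+K)^2\sum_{j\ge0}(j+1)(j+2)(j+3)\varrho^j=48(1+K)^6 .\qedhere
\]
\end{proof}

We now localize. Let $e_1,\dots,e_m$ be a uniformly random ordering of $E$. Let $\mu_k$ be $\mu$ conditioned on the states of $e_1,\dots,e_k$ in an independent sample from $\mu$. This is a measure-valued martingale, and the chain rule gives
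\begin{equation}\label{eq:chain}
H(p\tc\mu)=\ent_\mu g^2=\sum_{k=0}^{m-1}\bbE\Big[\ent_{\mu_k}\,\mu_k\big[g^2\,\big|\,\mathbf 1(e_{k+1}\in M)\big]\Big].
\end{equation}
Apart from the revealed edges, $\mu_k$ is the monomer-dimer measure on a subgraph $G_k$. This subgraph consists of the unrevealed edges that meet no revealed edge of the sample, and it satisfies \eqref{eq:K}. If $e=e_{k+1}$ is not in $G_k$, the entropy in \eqref{eq:chain} vanishes. Otherwise $b=\mu_k(e\in M)$ satisfies
\begin{equation}\label{eq:b}
b\ge\frac{\lambda_e}{(1+K)^2},\qquad\frac b{1-b}\le\lambda_e\le K.
\end{equation}

Consider first the edges with $\lambda_e\ge\eta$. For a Bernoulli measure with parameter $b$, the two-point log-Sobolev inequality \cite[Theorem A.2]{DSC} states that
\[
\ent\,\phi^2\le\frac{\log((1-b)/b)}{1-2b}\,\var\phi\le\Big(2+\log\frac1{\min\{b,1-b\}}\Big)\var\phi .
\]
By \eqref{eq:b}, the entropy in \eqref{eq:chain} is then at most $\big(2+\log((1+K)^2/\eta)\big)\,\cV_e(\mu_k,g)$. Given $\mu_k$, the edge $e_{k+1}$ is uniform among the $m-k$ unrevealed edges. Averaged over the revealed states, the Dirichlet form of $\mu_k$ equals the sum of $\cE_h(g)$ over the unrevealed edges $h$. The mean of this sum is $\frac{m-k}m\cE(g)$. Lemma~\ref{lem:local} therefore gives
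\[
\bbE\big[\cV_{e_{k+1}}(\mu_k,g)\,;\ e_{k+1}\in G_k\big]\le\frac{48(1+K)^6}m\,\cE(g).
\]
Summing over $k$ produces the first term in the theorem.

Now fix an edge $e$ with $\lambda_e<\eta$, and fix the ordering. Let $a$ be the conditional $p$-probability of $e\in M$ given the states of the earlier edges. The contribution of $e$ to \eqref{eq:chain} is the $p$-average of
\[
a\log\frac ab+(1-a)\log\frac{1-a}{1-b}\le a\log\frac1b+\log\frac1{1-b}\le a\log\frac{(1+K)^2}{\lambda_e}+\lambda_e .
\]
The $p$-average of $a$ is $x_e(p)$. This gives the second term. \qed

\section{Kac's program for a finite population}\label{sec:kac}

\subsection{A defective inequality for the particle system}
Let $x$ have slack $\delta$. Let $F$ be an exchangeable law on the populations with $\sum_i\mathbf 1_{M_i}=Nx$, and let $F'$ be the law of the next generation, listed in random order. As in \eqref{eq:pyth},
\[
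\bar H(F):=\frac1NH(F\tc\pi_x^{\otimes N})=S(\pi_x)-\frac1NS(F).
\]

\begin{proposition}\label{prop:kac}
For every $\eta\in(0,1]$,
\[
\bar H(F)\le\frac{6L(\eta)}{\kappa\,\theta^{10}}\Big(\bar H(F)-\bar H(F')+\frac{Cn^3}{\delta^{1/2}N^{1/4}}\Big)+\theta^{-10}m\sqrt\eta .
\]
\end{proposition}

The coefficient of the entropy production does not depend on $N$, and $F$ is not assumed to be close to a product measure. We will apply Theorem~\ref{th:nlsi} to conditional laws of one particle. Their marginals are only close to $x$, so we first show how to correct them.

\begin{lemma}\label{lem:repair}
For every $q\in\cP(\Omega)$ there is $\tilde q$ with marginals $x$ such that $\|q-\tilde q\|_{\TV}\le2\|x(q)-x\|_1/\delta$.
\end{lemma}

\begin{proof}
Put $x'=x(q)$ and $s=\|x'-x\|_1/\delta$. We may assume that $0<s<1$. In a sample from $q$, delete each edge $e$ with $x'_e>x_e$ with probability $1-x_e/x'_e$. The resulting law $q'$ has marginals $x\wedge x'$, and $\|q-q'\|_{\TV}\le\delta s$.

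Deleting edges in the same way shows that $\cM$ is closed under decreasing coordinates, so $x\wedge x'\in(1-\delta)\cM$. The nonnegative vector $(x-x')_+/s$ has $\ell^1$ norm at most $\delta$, so it lies in $\delta\cM$. The sum of these two vectors is therefore $x(\zeta)$ for some $\zeta\in\cP(\Omega)$. Take $\tilde q=(1-s)q'+s\zeta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kac}]
Let $(M_1,\dots,M_N)$ have law $F$, and put $h_k=S(M_{k+1}\tc M_1,\dots,M_k)$. By exchangeability, $n^2\ge h_0\ge\dots\ge h_{N-1}\ge0$.

Choose $k$ uniformly in $\{0,2,\dots,N-2\}$. Given $M_1,\dots,M_k$, let $q$ be the conditional law of $M_{k+1}$, and $R$ that of $(M_{k+1},M_{k+2})$. Let $\bbE$ denote the average over $k$ and $M_1,\dots,M_k$. Both marginals of $R$ equal $q$, and $S(F)=\sum_{i=0}^{N-1}h_i$. Hence
\begin{equation}\label{eq:mi}
\bbE H(R\tc q\otimes q)=\bbE[h_k-h_{k+1}]\le\frac{2n^2}N,\qquad\frac{S(F)}N\ge\bbE S(q)-\frac{n^2}N .
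\end{equation}

By exchangeability and conservation, $x(q)=\frac1{N-k}\sum_{i>k}\mathbf 1_{M_i}$. For fixed $k$, the coordinate $x_e(q)$ is the mean of $N-k$ draws without replacement from $N$ bits with mean $x_e$. Its variance is at most $1/(N-k)$. Averaging over $k$ gives $\bbE\|x(q)-x\|_1\le2m/\sqrt N$. Let $\tilde q$ be given by Lemma~\ref{lem:repair}, and put $\tau=\|q-\tilde q\|_{\TV}$. Then
\begin{equation}\label{eq:tau}
\bbE\tau\le\bbE\sqrt\tau\le\sqrt2\,n\,\delta^{-1/2}N^{-1/4}.
\end{equation}
Fano's inequality, applied to an optimal coupling, gives $|S(q)-S(\tilde q)|\le\tau\log|\Omega|+2\sqrt\tau$. With \eqref{eq:pyth} and \eqref{eq:mi}, we get
\begin{equation}\label{eq:entchaos}
\bar H(F)\le\bbE H(\tilde q\tc\pi_x)+Cn^3\delta^{-1/2}N^{-1/4}.
\end{equation}

We turn to the entropy production. By exchangeability we may take the colliding pairs to be $Z_i=(M_{2i-1},M_{2i})$. Call their offspring $Z_i'$. Random relabelling does not decrease entropy. Moreover, given $Z_{<i}$, the variables $Z_i'$ and $Z'_{<i}$ are independent. Thus
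\[
S(F')\ge\sum_iS(Z_i'\tc Z'_{<i})\ge\sum_iS(Z_i'\tc Z_{<i}).
\]
Subtracting $S(F)=\sum_iS(Z_i\tc Z_{<i})$ and using Lemma~\ref{lem:H},
\begin{equation}\label{eq:gain}
\bar H(F)-\bar H(F')\ge\tfrac12\,\bbE[S(RQ)-S(R)]\ge\tfrac12\,\bbE\cG(R).
\end{equation}

The map $\phi\mapsto(\|\phi\|^2-\|Q\phi\|^2)^{1/2}$ is a seminorm bounded by $\|\phi\|$. For probabilities $\nu,\nu'$, the quantity $\|\sqrt\nu-\sqrt{\nu'}\|^2$ is bounded both by $H(\nu\tc\nu')$ and by $2\|\nu-\nu'\|_{\TV}$. Comparing $\tilde q\otimes\tilde q$ with $R$ through $q\otimes q$, we find
\[
\kappa\,\cD(\tilde q)\le\cG(\tilde q\otimes\tilde q)\le3\cG(R)+3H(R\tc q\otimes q)+12\tau .
\]
By \eqref{eq:mi}, \eqref{eq:tau} and \eqref{eq:gain},
\[
\kappa\,\bbE\cD(\tilde q)\le6\big(\bar H(F)-\bar H(F')\big)+Cn^3\delta^{-1/2}N^{-1/4}.
\]
To conclude, apply Theorem~\ref{th:nlsi} to $\tilde q$ in \eqref{eq:entchaos}.
\end{proof}

\subsection{Proof of Theorem \ref{th:kac}}
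Take $\eta$ as in \eqref{eq:eta}, and put $\alpha''=\kappa\theta^{10}/(6L(\eta))$. For $N$ as in the theorem, Proposition~\ref{prop:kac} gives
\[
\bar H(F_t)\le\big(\bar H(F_t)-\bar H(F_{t+1})\big)/\alpha''+\varepsilon/2 .
\]
Hence $\bar H(F_t)\le\varepsilon/2+(1-\alpha'')^tn^2$, which is at most $\varepsilon$ for $t\ge T(\varepsilon)$. Each particle has marginals $x$, so the relative entropy of $j$ particles equals $\sum_{k<j}(S(\pi_x)-h_k)$. Since $h_k$ is nonincreasing, this is at most $j\bar H(F_t)$. \qed

\section{Slow convergence and nested blossoms}\label{sec:slow}

We construct an observable that is not a function of the marginals, and whose expectation changes only when certain pairs of vertices are exposed together. A chain of nested odd sets then makes these events exponentially rare.

\subsection{An almost conserved quantity}
The graph $G_k$, $k\ge0$, has $n=2k+5$ vertices, called $s,s',c$ and $a_j,b_j$ for $0\le j\le k$. Each of $s,s'$ is joined to each of $a_0,b_0,c$. The other edges form a ladder, with \emph{rails} $a_ja_{j+1}$ and $b_jb_{j+1}$ for $0\le j<k$, and \emph{rungs} $a_jb_j$ for $1\le j\le k$. This graph is planar and has maximum degree three, and $G_0=K_{2,3}$.

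Label $a_0,b_0,c$ by $1,2,3$ modulo $3$. The \emph{type} of a matching is the pair $(i,i')$ of partners of $s$ and $s'$, where we write $*$ if the vertex is exposed. Set $\chi(M)=\pm1$ if $i'=i\pm1$, and $\chi(M)=0$ if the type contains $*$. Let $B=(X_s\cup X_{s'})\cap X_c$.

\begin{lemma}\label{lem:charge}
For every collision kernel on $G_k$,
\[
\big|p_{t+1}[\chi]-p_t[\chi]\big|\le4\big(p_t(B)+p_{t+1}(B)\big).
\]
\end{lemma}

\begin{proof}
Let the parents have types $(i,i')$ and $(l,l')$. A collision preserves the multiset of partners of $s$, and that of $s'$. So if it changes the unordered pair of types, then $i\ne l$, $i'\ne l'$, and the new types are $(i,l')$ and $(l,i')$.

Consider a matching outside $B$. If its first coordinate is $1$, $2$, $3$ or $*$, its second coordinate lies in $\{2,3\}$, $\{1,3\}$, $\{1,2,*\}$ or $\{3\}$, respectively. No two of these sets share two elements. Hence $\chi(M)+\chi(M')$ can change only if a parent or an offspring lies in $B$. This has probability at most $2p_t(B)+2p_{t+1}(B)$. The change is at most $4$ in absolute value, and its expectation is $2(p_{t+1}[\chi]-p_t[\chi])$.
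\end{proof}

The automorphism $s\leftrightarrow s'$ reverses the sign of $\chi$. If it preserves $x$, then it preserves $\pi_x$, and so $\pi_x[\chi]=0$. In that case $\|p-\pi_x\|_{\TV}\ge\frac12p[\chi]$ for every $p$.

\begin{proof}[Proof of Theorem \ref{th:slow}(1)]
On $G_0$, let $p_0$ give mass $\delta$ to the empty matching and mass $(1-\delta)/3$ to each of the three matchings with $\chi=1$. All marginals equal $(1-\delta)/3$. Hence $\pi_x[\chi]=0$, and $p_t(B)\le p_t(X_s)+p_t(X_{s'})=2\delta$. Lemma~\ref{lem:charge} gives $p_t[\chi]\ge1-\delta-16\delta t$.
\end{proof}

\subsection{The ladder estimate}
From now on $k$ is large. Let $U_j=\{s,s',c\}\cup\{a_i,b_i:i\le j\}$, a set of size $2j+5$. Call a matching \emph{regular} if it has $j+2$ edges inside $U_j$ for every $0\le j\le k$.

A regular matching exposes exactly one vertex, which is neither $s$ nor $s'$. Every other vertex is exposed by exactly two regular matchings, and these are exchanged by $s\leftrightarrow s'$. Both facts are clear for $k=0$ and follow in general by induction. Indeed, a regular matching of $G_{j+1}$ is a regular matching of $G_j$ with one more edge, of one of three kinds:
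\begin{itemize}
\item the rung $a_{j+1}b_{j+1}$, which keeps the exposed vertex;
\item the rail $a_ja_{j+1}$, which moves it from $a_j$ to $b_{j+1}$;
\item the rail $b_jb_{j+1}$, which moves it from $b_j$ to $a_{j+1}$.
\end{itemize}
In particular, a regular matching exposing $a_{j+1}$ contains $b_jb_{j+1}$, and one exposing $b_{j+1}$ contains $a_ja_{j+1}$.

Let $\nu$ be uniform on the regular matchings, and put $\delta=n^{-6}$ and $x=(1-\delta)x(\nu)$. This vector is positive, has slack $\delta$, and is invariant under $s\leftrightarrow s'$. Under any $p$ with marginals $x$, the expected number of edges inside $U_j$ is $(1-\delta)(j+2)$. By Markov's inequality,
\begin{equation}\label{eq:irreg}
p(M\text{ is not regular})\le\sum_{j=0}^k\delta(j+2)\le n^{-4}.
\end{equation}
Also $p(X_w)\ge1/n$ for $w\ne s,s'$. Applying these two facts to $\pi_x$ and using its symmetry, we obtain
\begin{equation}\label{eq:pireg}
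\pi_x(M)\ge\frac1{3n}\qquad\text{for every regular }M.
\end{equation}

\begin{lemma}\label{lem:ladder}
Suppose that $p$ has marginals $x$, and that $p(M)\ge1/(4n)$ for every regular $M$. Then
\[
p(B)\le C\big(n^22^{-k}+n^5\,\cD(p)\big).
\]
\end{lemma}

\begin{proof}
Write $\cD=\cD(p)$. Suppose that $M'$ is regular and that $T_u$ maps $A\times\{M'\}$ into $A_1\times A_2$. Then \eqref{eq:switch} gives
\begin{equation}\label{eq:partner}
p(A)\le8n\big(p(A_1)\,p(A_2)+\cD\big).
\end{equation}
Put $r_j=y_{a_jb_j}$. Fix $j<k$, and let $Y$ be the set of matchings that contain $b_jb_{j+1}$ and expose $a_j$. The only edges leaving $U_j$ are $a_ja_{j+1}$ and $b_jb_{j+1}$. We apply \eqref{eq:partner} three times.

First, let $A=X_{a_j}\cap X_{b_j}$, let $M'$ expose $a_{j+1}$, and let $u=b_j$. The path from $u$ leaves $U_j$ through $b_jb_{j+1}$. It cannot return, because $a_ja_{j+1}$ is in neither matching. So the first offspring lies in $Y$, and
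\[
r_j\le8n\big(p(Y)+\cD\big).
\]

Second, let $A=Y$, let $M'$ expose $b_{j+1}$, and let $u=a_j$. The path leaves $U_j$ through $a_ja_{j+1}$. It cannot reach $b_{j+1}$, since the only edge of $M\cup M'$ at that vertex is $b_jb_{j+1}$. The first offspring contains both rails leaving $U_j$, so it is not regular. The second offspring exposes $a_j$ and $b_{j+1}$. By \eqref{eq:irreg},
\[
p(Y)\le8n\big(n^{-4}\,y_{a_jb_{j+1}}+\cD\big).
\]

Third, let $A=X_{a_j}\cap X_{b_{j+1}}$, let $M'$ expose $a_{j+1}$, and let $u=b_{j+1}$. The path enters $U_j$ through $b_jb_{j+1}$ and cannot leave. The second offspring exposes $a_{j+1}$ and $b_{j+1}$, so
\[
y_{a_jb_{j+1}}\le8n\big(r_{j+1}+\cD\big).
\]
For $n\ge1024$, these three bounds give $r_j\le\frac12r_{j+1}+Cn^3\cD$. Hence $r_0\le2^{-k}+Cn^3\cD$.

Finally, apply \eqref{eq:partner} twice with $u=s$. Take $A=X_s\cap X_c$, and let $M'$ be the regular matching that contains $sc$ and exposes $a_0$. The single edge $sc$ is switched, which gives $y_{sc}\le8n(y_{sa_0}+\cD)$. Next take $A=X_s\cap X_{a_0}$, and let $M'$ contain $sa_0$ and expose $b_0$. This gives $y_{sa_0}\le8n(r_0+\cD)$. The same bounds hold for $s'$, and $p(B)\le y_{sc}+y_{s'c}$.
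\end{proof}

\subsection{Proof of Theorem \ref{th:slow}(2)}
Let $\xi=\kappa n^{-7}$, and let $\mathcal R$ be the set of the six regular matchings that contain all the rungs. Define
\[
p_0(M)=\pi_x(M)+\xi\,\chi(M)\,\mathbf 1(M\in\mathcal R).
\]
The sum of $\chi$ over $\mathcal R$ vanishes, and so does its sum over the elements of $\mathcal R$ that contain any given edge. With \eqref{eq:pireg}, this shows that $p_0$ is a probability with full support and marginals $x$. Moreover,
\[
p_0[\chi]=6\xi,\qquad H(p_0\tc\pi_x)\le\sum_M\frac{(p_0(M)-\pi_x(M))^2}{\pi_x(M)}\le18n\xi^2 .
\]
By Lemma~\ref{lem:H} and Pinsker's inequality,
\[
\sum_{t\ge0}\cD(p_t)\le\frac{36n\xi^2}\kappa,\qquad\|p_t-\pi_x\|_{\TV}\le3\sqrt n\,\xi\le\frac1{12n}.
\]
By the second bound and \eqref{eq:pireg}, Lemma~\ref{lem:ladder} applies to every $p_t$. Summing Lemma~\ref{lem:charge} over time, we get for $t\ge1$
\[
\big|p_t[\chi]-6\xi\big|\le8\sum_{i=0}^tp_i(B)\le C\Big(t\,n^22^{-k}+\frac{n^6\xi^2}\kappa\Big).
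\]
If $t\le\kappa2^{n/3}$, the right side is at most $C\xi(n^92^{n/3-k}+1/n)$. Since $k=(n-5)/2$, this is at most $4\xi$ for large $n$. Hence $p_t[\chi]\ge2\xi$, and $\|p_t-\pi_x\|_{\TV}\ge\xi$. \qed

\subsection{Open problems: sharp rates?}
On general graphs, Theorems~\ref{th:main} and~\ref{th:slow} place the worst-case dependence on the slack between $\exp(\delta^{-1/6}/C)$ and $\exp(C\delta^{-1}\log\delta^{-1})$. On bipartite graphs it lies between $\delta^{-1}$ and $\delta^{-20}$, up to constants and logarithms. We do not know the correct exponents. For uniform crossover at fixed slack, it is natural to expect convergence in a polylogarithmic number of generations, which \eqref{eq:rate} cannot detect. Finally, Theorem~\ref{th:kac} controls the entropy per particle and does not bound the mixing time of the particle system. A full analogue of the particle inequality in \cite{CM} would require a version of Proposition~\ref{prop:kac}, relative to the stationary law of the particles, with no additive error.

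\end{document}
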